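\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{Definition}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hm}{\hat{\mu}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Closed characteristics and the convex hull]{Closed characteristics on a star-shaped hypersurface and the capacity of its convex hull}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-degenerate star-shaped hypersurface in $\R^{2n}$ has at least $n$ simple closed characteristics if its least action is at least half of the capacity $c$ of its convex hull. The proof rests on a sharp inequality: when there are finitely many simple closed characteristics, each of them has mean index at least $2/c$ times its action.
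\end{abstract}

\maketitle

\section{Introduction}

Counting periodic motions of a given energy is one of the oldest problems in Hamiltonian dynamics. These motions depend only on the energy level, and they are called its closed characteristics. P.~Rabinowitz proved that a compact star-shaped hypersurface in $\R^{2n}$ always has one \cite{R}. An irrational ellipsoid has exactly $n$ simple closed characteristics, and the \emph{multiplicity conjecture} asserts that no star-shaped hypersurface has fewer; see \cite{CGG1} for its history.

For an arbitrary non-degenerate hypersurface, M.~Abreu, J.~Gutt, J.~Kang, and L.~Macarini found two \cite{AGKM}. There are two main kinds of hypotheses under which $n$ are known to exist. The first is pinching. I.~Ekeland and J.-M.~Lasry treated convex hypersurfaces lying between concentric spheres whose radii have ratio less than $\sqrt{2}$ \cite{EL}, and this was extended to star-shaped hypersurfaces in \cite{BLMR}. The second is convexity, or a condition on the indices of all closed characteristics. Y.~Long and C.~Zhu settled the non-degenerate convex case \cite{LZ}, and convexity was replaced by index conditions in \cite{GK, DLLW1}. E.~\c{C}ineli, V.~Ginzburg, and B.~G\"urel settled the dynamically convex case without assuming non-degeneracy \cite{CGG1}. Recently, Z.~Fan and Z.~Zhao proved the conjecture for non-degenerate hypersurfaces on which every mean index is at least one \cite{FZ}.

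We prove the conjecture for all non-degenerate hypersurfaces whose least action is at least half of that of the convex hull. Nothing is assumed about indices. This class contains the non-degenerate convex hypersurfaces and the non-degenerate hypersurfaces pinched between spheres as above, and it allows the ball in the pinching condition to be replaced by any convex body. We do not obtain the conjecture in full: outside this class our lower bound is only a fraction of $n$.

The proof uses the cyclic symmetry of a discretized action functional. The loops fixed by $\Z_p$ are the $p$-fold iterates, so a cohomology class at action $t$ produces an equivariant class at action $pt$ which is non-zero on the fixed set. We show that the least degree of such a class falls by at least two whenever the action is lowered by more than the capacity of the convex hull. The iterates of a closed characteristic with small mean index cannot keep up with this rate, and hence other closed characteristics must appear.

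Throughout, a \emph{star-shaped hypersurface} is a smooth compact hypersurface $\Sigma\subset\R^{2n}=\mathbb{C}^n$ which meets each ray from the origin once and transversally. We write $z=x+iy$. A \emph{closed characteristic} $\gamma$ is a periodic orbit of the Reeb flow of $\frac12(x\,dy-y\,dx)$ on $\Sigma$, taken up to a shift of time. Its period $A(\gamma)$ is its \emph{action}, and $A_{\min}$ is the least action. We call $\gamma$ \emph{simple} if it is not an iterate, and \emph{non-degenerate} if $1$ is not an eigenvalue of its linearized return map. We call $\Sigma$ \emph{non-degenerate} if all closed characteristics, including the iterated ones, are so.

Let $X$ be a compact set whose convex hull contains the origin in its interior, and let $h_X(\xi)=\max_{z\in X}\langle \xi,z\rangle$. Put
\begin{equation}\label{e11}
c(X)=\inf_v\ \frac{1}{4a(v)}\bigg(\int h_X(-i\dot v)\,dt\bigg)^2,\qquad a(v)=\int_v x\,dy,
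\end{equation}
where $v$ runs over the immersed $C^1$ loops with $a(v)>0$. By Clarke's dual action principle \cite{Cl, AO}, this is the Ekeland--Hofer--Zehnder capacity of the convex hull of $X$. In particular, $c(\Sigma)=A_{\min}$ if $\Sigma$ is convex. Our proofs use only the formula \eqref{e11}.

\begin{theo}\label{t11}
Let $\Sigma\subset\R^{2n}$ be a non-degenerate star-shaped hypersurface, and let $\Lambda=c(\Sigma)/A_{\min}$. If $\Lambda\le 2$, then $\Sigma$ has at least $n$ simple closed characteristics. If $\Lambda>2$, then it has at least $n/(\Lambda-1)$.
\end{theo}

\begin{cor}\label{c12}
Let $K\subset\R^{2n}$ be any convex body with the origin in its interior, and let $\Sigma\subset\sqrt2\,K$ be a non-degenerate star-shaped hypersurface. If no tangent hyperplane of $\Sigma$ meets the interior of $K$, then $\Sigma$ has at least $n$ simple closed characteristics.
\end{cor}

The new ingredient is the next theorem. In it, $\hm(\gamma)$ is the mean index of $\gamma$, and $\cN(T)\le\infty$ is the number of simple closed characteristics of action at most $T$. Only one closed characteristic is required to be non-degenerate.

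\begin{theo}\label{t13}
Let $\Sigma\subset\R^{2n}$ be a star-shaped hypersurface. Suppose that it has a non-degenerate simple closed characteristic $\gamma$ with
\[
\hm(\gamma)<\frac{2A(\gamma)}{c(\Sigma)}.
\]
Then $\liminf_{T\to\infty}\cN(T)/T>0$. For every $n$, the statement is false if $2$ is replaced by a larger constant.
\end{theo}

\begin{proof}
We may assume that $\cN(T)$ is finite for every $T$. The first claim is then obtained by combining Proposition \ref{p61} with Proposition \ref{p62}. The second is Remark \ref{r63}.
\end{proof}

The closest earlier result is due to \c{C}ineli, Ginzburg, and G\"urel: a non-degenerate star-shaped hypersurface with a closed characteristic of negative mean index has infinitely many simple ones \cite[Theorem B]{CGG2}. For Theorem \ref{t11} it is essential that our threshold is positive, and the constant $2$ there comes from its exact value. Theorem \ref{t13} also confirms, for non-degenerate closed characteristics, the conjecture of H.~Duan, H.~Liu, Y.~Long, and W.~Wang that no mean index vanishes when there are finitely many simple closed characteristics \cite[Conjecture 1.5]{DLLW2}.

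Localization for $\Z_p$ was developed in Floer theory by P.~Seidel \cite{Se} and by E.~Shelukhin and J.~Zhao \cite{SZ}. Shelukhin used it to find periodic orbits \cite{Sh}, and S.~Allais carried his argument over to generating functions \cite{Al}. For Reeb flows, the idea of combining it with a uniform vanishing theorem comes from \cite{CGG1, CGG2}. We prove the versions that we need by finite-dimensional arguments.

\section{Background and notation}

Fix $\Sigma$, and write $c=c(\Sigma)$ and $h=h_\Sigma$. Let $H:\R^{2n}\to[0,\infty)$ be the function with $H^{-1}(1)=\Sigma$ and $H(rz)=r^2H(z)$ for $r\ge0$. We call a function with the latter property \emph{homogeneous}. The flow $\varphi^t$ of $\dot z=i\nabla H(z)$ commutes with positive dilations, is smooth away from the origin, and restricts to the Reeb flow on $\Sigma$. By the definition of $h$,
\begin{equation}\label{e21}
\langle \xi,z\rangle\le h(\xi)\sqrt{H(z)}\quad\text{for all }\xi,z\in\R^{2n}.
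\end{equation}

The mean index $\hm(\gamma)$ is that of the path $d\varphi^t(\gamma(0))$, $0\le t\le A(\gamma)$. It satisfies $\hm(\gamma^m)=m\hm(\gamma)$. If $\gamma$ is non-degenerate, $\mu(\gamma)$ denotes its Conley--Zehnder index. We use the normalization in which the shortest closed characteristic of an irrational ellipsoid has index $n+1$. Suppose that $\Sigma$ is non-degenerate. An iterate $\gamma^m$ of a simple $\gamma$ is called \emph{good} if $\mu(\gamma^m)\equiv\mu(\gamma)\bmod 2$.

\begin{theo}\label{t21}\cite{L, GK}
If all iterates of $\gamma$ are non-degenerate, there are an integer $l$ and irrational numbers $\theta_1,\dots,\theta_q$, with $q\ge0$, such that for all $m\ge1$,
\[
\mu(\gamma^m)=ml+\sum_{j=1}^q\big(2\lfloor m\theta_j\rfloor+1\big),\qquad \hm(\gamma)=l+2\sum_{j=1}^q\theta_j.
\]
\end{theo}

\begin{theo}\label{t22}\cite{GG}
If $\Sigma$ is non-degenerate, the good closed characteristics, graded by $\mu$, form a basis of a chain complex over $\Q$ whose homology is $\Q$ in the degrees $n+1,n+3,n+5,\dots$ and is zero in all other degrees.
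\end{theo}

We next recall M.~Chaperon's discrete action \cite{Ch}, for homogeneous maps as in \cite{Gi}. Write $\varphi^\tau(x,y)=(X,Y)$. The Hessian of $H$ is bounded, so $\varphi^\tau-\mathrm{id}$ has Lipschitz constant $O(\tau)$. Hence there is $\varepsilon>0$ such that $(x,Y)$ are global coordinates for $0\le\tau\le\varepsilon$. The form $(Y-y)\,dx-(X-x)\,dY$ is closed, and it has a unique homogeneous primitive $f_\tau(x,Y)$. Thus
\begin{equation}\label{e22}
\varphi^\tau(x,y)=(X,Y)\iff Y-y=\partial_xf_\tau(x,Y),\quad X-x=-\partial_Yf_\tau(x,Y).
\end{equation}
The function $f_\tau(x,Y)$ is $C^1$ in all variables and smooth where $(x,Y)\ne0$, and $f_0=0$. Differentiating \eqref{e22} gives the Hamilton--Jacobi equation $\partial_\tau f_\tau(x,Y)=H(X,Y)$. Since $|X-x|=O(\tau)|(x,Y)|$, there is a constant $C_0$ with
\begin{equation}\label{e23}
\partial_\tau f_\tau>0\ \text{ away from the origin},\qquad f_\tau\ge(1-C_0\tau)\,\tau H.
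\end{equation}

Let $V_N=(\R^{2n})^N$. For $w=(z_j)_{j\in\Z_N}\in V_N$ with $z_j=(x_j,y_j)$, put $\zeta_j(w)=(x_j,y_{j+1})$. For $\tau\in[0,\varepsilon]^N$, put $|\tau|=\sum\tau_j$ and
\[
Q(w)=\sum_{j\in\Z_N}\langle x_j,y_{j+1}-y_j\rangle,\qquad F_\tau(w)=Q(w)-\sum_{j\in\Z_N}f_{\tau_j}(\zeta_j(w)).
\]
Let $U_\tau=\{F_\tau<0\}$. If $\tau\le\tau'$ in every entry, then $U_\tau\subset U_{\tau'}$. By \eqref{e22}, $w$ is a critical point of $F_\tau$ exactly when $z_{j+1}=\varphi^{\tau_j}(z_j)$ for all $j$. So the critical points correspond to the fixed points of $\varphi^{|\tau|}$. When $\tau=(t/N,\dots,t/N)$, we write $F^N_t$ and $U^N_t$. These are invariant under the cyclic shift of the indices, which generates an action of $\Z_N$.

\begin{theo}\label{t23}\cite{M1, M2}
Let $w\ne0$ be a critical point of $F^N_t$, and let $\gamma$ be the corresponding closed characteristic of action $t$. The kernel of the Hessian at $w$ is isomorphic to $\ker(d\varphi^t(z_1)-I)$, and its Morse index $\iota$ satisfies $|\iota-nN-\hm(\gamma)|\le n$.
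\end{theo}

This combines the symplectic Morse index theorem, which says that $\iota-nN$ is the Maslov-type index of the linearized flow, with the standard bound for the distance from that index to the mean index.

Finally, let $p$ be an odd prime and $G=\Z_p$. Equivariant cohomology is always taken with coefficients in $\F_p$. Let $u\in H^2(BG)$ be the Euler class of the standard representation on $\mathbb{C}$. Multiplication by $u$ is injective on $H^*(BG)$. A real representation of $G$ without non-zero fixed vectors admits a complex structure, and its Euler class is a non-zero multiple of a power of $u$.

\begin{theo}\label{t24}\cite[Chapter VII]{SE}
Let $U$ be an open subset of a finite-dimensional vector space $V$, and let $G$ permute the factors of $V^p$ cyclically. A class $\alpha\in H^\ell(V,U;\F_p)$ has an external power
\[
\alpha^{[p]}\in H_G^{p\ell}\big(V^p,\ V^p\setminus(V\setminus U)^p\big).
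\]
Its restriction to the diagonal lies in $H^*(V,U;\F_p)\otimes H^*(BG)$, and the component in $H^\ell(V,U;\F_p)\otimes H^*(BG)$ is a non-zero multiple of $\alpha\otimes u^{\ell(p-1)/2}$.
\end{theo}

\section{Preliminaries}

In this section and in Sections 5 and 6, we assume that $\cN(T)$ is finite for all $T$. A number $t>0$ is \emph{regular} if it is not the action of a closed characteristic. In a bounded interval, all but finitely many positive numbers are regular. We attach cohomology groups to a regular number, and we show that no class survives when that number is lowered by more than $c$.

\begin{lem}\label{l31}
Let $F_r$, $0\le r\le1$, be homogeneous $C^1$ functions on a Euclidean space, depending continuously on $r$ in the $C^1$ topology on the unit sphere. Suppose that none of them has a non-zero critical point. Then the sets $\{F_r<0\}$ are homeomorphic to each other and have finitely generated homology. If $F_r$ is non-increasing in $r$, then the inclusion $\{F_0<0\}\subset\{F_1<0\}$ is a homotopy equivalence.
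\end{lem}

\begin{proof}
It is enough to work on the unit sphere. By Euler's identity, $0$ is a regular value of the restriction of $F_r$ to the sphere. So $\{F_r<0\}$ is the interior of a compact manifold with boundary. Given $r_0$, take a smooth vector field along which $F_{r_0}$ has positive derivative near its zero set. Its flow gives a collar of this zero set, in which the zero set of $F_r$ is a graph for all $r$ near $r_0$. This proves the claims locally in $r$, and hence on $[0,1]$.
\end{proof}

In particular, if $\tau\le\tau'$ and every number between $|\tau|$ and $|\tau'|$ is regular, then $U_\tau\subset U_{\tau'}$ is a homotopy equivalence.

\begin{Definition}\label{d32}
For a regular number $t$, an integer $d$, and a field $\F$, put
\[
E^d(t;\F)=H^{d+nN}(V_N,U_\tau;\F),\quad\text{where }\tau\in[0,\varepsilon]^N\text{ and }|\tau|=t.
\]
\end{Definition}

\begin{lem}\label{l33}
Up to isomorphism, $E^d(t;\F)$ does not depend on $N$ or $\tau$. The sum of these spaces over $d$ is finite-dimensional. If $E^d(t;\Q)\ne0$, then $E^d(t;\F_p)\neq0$ for every prime $p$.
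\end{lem}

\begin{proof}
For fixed $N$, apply Lemma \ref{l31} to the segment joining two choices of $\tau$. It remains to compare $\tau$ with $(\tau,0)\in[0,\varepsilon]^{N+1}$. In the coordinates $w\in V_N$, $\xi=x_{N+1}$, and $\eta=y_1-y_{N+1}$, we have
\[
F_{(\tau,0)}=\tilde F(w,\eta)+\langle\xi,\eta\rangle,\qquad \tilde F(w,0)=F_\tau(w).
\]
Consider $\tilde F(w,r\eta)+\langle\xi,\eta\rangle$ for $0\le r\le1$. At a critical point, the derivative in $\xi$ gives $\eta=0$. The derivative in $w$ then gives $w=0$, and the derivative in $\eta$ gives $\xi=0$. By Lemma \ref{l31}, we may therefore replace $F_{(\tau,0)}$ by $F_\tau(w)+\langle\xi,\eta\rangle$.

The form $\langle\xi,\eta\rangle$ has index $n$. After retracting its positive directions, the negative set is $\{(w,e)\in V_N\times\R^n: F_\tau(w)<|e|^2\}$. The inclusion of this set in $\{F_\tau(w)<0\}\cup\{e\ne0\}$ is a homotopy equivalence over each of these two open sets and over their intersection. By the K\"unneth formula, the relative cohomology is that of $(V_N,U_\tau)$ shifted by $n$. The last two claims follow from Lemma \ref{l31} and the universal coefficient theorem.
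\end{proof}

\begin{lem}\label{l34}
Let $s<s'$ be regular, and let $N\varepsilon>s'$.
\begin{enumerate}
\item If $H^{d+nN}(V_N,U^N_{s'};\F)\to H^{d+nN}(V_N,U^N_s;\F)$ is not injective, then there is a closed characteristic $\gamma$ with $s<A(\gamma)<s'$ and $|\hm(\gamma)-d|\le3n$.
\item Let $\gamma$ be simple, let $m$ be odd, and suppose that $\gamma^m$ is non-degenerate and that $mA(\gamma)$ is the only action in $[s,s']$. Then $E^d(s;\Q)$ or $E^d(s';\Q)$ is non-zero for some $d\le m\hm(\gamma)+n+1$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit $N$ from the notation. By subdividing the interval, we may assume in both parts that $[s,s']$ contains exactly one action $t$. We use the exact sequence
\begin{multline*}
H^{j-1}(U_{s'},U_s)\to H^j(V,U_{s'})\to H^j(V,U_s)\\
\to H^j(U_{s'},U_s)\to H^{j+1}(V,U_{s'}).
\end{multline*}
By \eqref{e23}, $\partial_rF_r(w)<0$ for $w\ne0$. Hence, on the part of the unit sphere where $F_0>0>F_{N\varepsilon}$, the equation $F_{\rho(w)}(w)=0$ defines a $C^1$ function $\rho$. There $U_r$ is given by $\rho<r$, and $\rho^{-1}[s,s']$ is compact. By Euler's identity, the critical points of $\rho$ at the level $t$ are the unit critical points of $F_t$. They form one circle for each closed characteristic of action $t$. Near these circles $\rho$ is smooth, and on them its Hessian is a positive multiple of that of $F_t$ restricted to the tangent space of the sphere. The radial direction is in the kernel of the Hessian of $F_t$. So $\rho$ has the index $\iota$ of Theorem \ref{t23}, and its nullity is at most $2n-1$.

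(1) Make a $C^2$-small perturbation of $\rho$ near the circles so that its critical points become non-degenerate. Those which come from a circle of index $\iota$ have indices in $[\iota,\iota+2n-1]$. By assumption $H^{d+nN-1}(U_{s'},U_s)\ne0$, so $d+nN-1$ lies in such an interval. The claim follows from Theorem \ref{t23}.

(2) By Lemma \ref{l33}, we may take $N$ even. The circle of $\gamma^m$ is a Morse--Bott critical manifold of $\rho$. The shift by $N/2$ preserves $\rho$. It acts on this circle as $\varphi^{mA(\gamma)/2}$ acts on the image of $\gamma$, which is freely because $m$ is odd. The negative bundle is therefore pulled back by a connected double covering of a circle, and so it is orientable. Thus this circle contributes a summand $\Q$ to $H^\iota(U_{s'},U_s;\Q)$. By exactness, $H^\iota(V,U_s;\Q)$ or $H^{\iota+1}(V,U_{s'};\Q)$ is non-zero, and $\iota-nN\le m\hm(\gamma)+n$.
\end{proof}

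The next lemma is a counterpart of the uniform vanishing of filtered symplectic homology \cite{GS}. We obtain the constant $c$ by adding a loop which nearly attains the infimum \eqref{e11}.

\begin{lem}\label{l35}
For each $c'>c$ there is an integer $M$ with the following property. If $s$ and $s'$ are regular, $s'\ge s+c'$, and $N\ge\max\{2M,2s'/\varepsilon\}$, then the restriction
\[
H^*(V_N,U^N_{s'};\F)\to H^*(V_N,U^N_s;\F)
\]
is zero for every field $\F$.
\end{lem}

\begin{proof}
Choose a loop for which the expression in \eqref{e11} is less than $c'$. After translating and reparametrizing it, we have a $C^1$ map $v:[0,1]\to\R^{2n}$ such that $v(0)=v(1)=0$, the function $h(-i\dot v)$ is a constant $\ell$, and $\ell^2/(4a(v))<c'$. For $M\ge2$ and $N\ge2M$, define $\mathbf{v}=(v_j)\in V_N$ by $v_j=v((j-1)/M)$ for $1\le j\le M+1$, and $v_j=0$ otherwise. Put $\xi_j=-i(v_{j+1}-v_j)$. Since $v_1=v_{M+1}=0$, both $\xi_j$ and $\zeta_j(\mathbf v)$ vanish for $M<j\le N$.

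The number $Q(\mathbf v)$ does not depend on $N$. As $M\to\infty$, we have $Q(\mathbf v)\to a(v)$ and $M\sum h(\xi_j)^2\to\ell^2$. Hence we can fix $M$ such that $\sigma=c'/M\le\varepsilon$, $Q(\mathbf v)>0$, and
\[
\kappa:=\frac{1}{4Q(\mathbf v)}\sum_{j=1}^Mh(\xi_j)^2\ <\ \kappa':=(1-C_0\sigma)\sigma.
\]

Let $w\in V_N$, $r\ge0$, and $w'=w+r\mathbf v$. Summation by parts gives $dQ(\mathbf v)\,w'=\sum_{j=1}^M\langle\xi_j,\zeta_j(w')\rangle$. Expand $Q(w)=Q(w'-r\mathbf v)$, and use \eqref{e21} and the Cauchy--Schwarz inequality. We get
\[
Q(w')-Q(w)=r\sum_{j=1}^M\langle\xi_j,\zeta_j(w')\rangle-r^2Q(\mathbf v)\le\kappa\sum_{j=1}^MH(\zeta_j(w')).
\]
Let $\upsilon\in[0,\varepsilon]^N$ have its first $M$ entries equal to $0$ and the others equal to $s/(N-M)$. Let $\upsilon'\in[0,\varepsilon]^N$ have its first $M$ entries equal to $\sigma$ and the others equal to $(s'-c')/(N-M)$. Then $\upsilon\le\upsilon'$, $|\upsilon|=s$, and $|\upsilon'|=s'$. Since $\zeta_j(w')=\zeta_j(w)$ for $j>M$, the last inequality and \eqref{e23} give
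\[
F_{\upsilon'}(w+r\mathbf v)\le F_\upsilon(w)-(\kappa'-\kappa)\sum_{j=1}^MH(\zeta_j(w+r\mathbf v)).
\]
Taking $w=0$ shows that $\mathbf v\in U_{\upsilon'}$. It follows that $(1-r)w+r\mathbf v\in U_{\upsilon'}$ for all $w\in U_\upsilon$ and $0\le r\le 1$. So $U_\upsilon$ is contractible in $U_{\upsilon'}$, and $H^*(V_N,U_{\upsilon'})\to H^*(V_N,U_\upsilon)$ is zero.

To finish, join the constant tuples with sums $s$ and $s'$ to $\upsilon$ and $\upsilon'$ by segments $\tau(r)\le\tau'(r)$, $0\le r\le1$. For nearby $r_1$ and $r_2$, let $\bar\tau$ be the entrywise maximum of $\tau(r_1)$ and $\tau(r_2)$, and define $\bar\tau'$ in the same way. Then $\bar\tau\le\bar\tau'$. The regular numbers form an open set, so the inclusions $U_{\tau(r_j)}\subset U_{\bar\tau}$ and $U_{\tau'(r_j)}\subset U_{\bar\tau'}$ are homotopy equivalences by Lemma \ref{l31}. Hence the rank of $H^*(V_N,U_{\tau'(r)})\to H^*(V_N,U_{\tau(r)})$ is locally constant in $r$. It is zero at one end, and therefore at the other.
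\end{proof}

\section{Proof of Theorem \ref{t11}}

Here we deduce Theorem \ref{t11} from Theorem \ref{t13}; the remaining sections do not depend on this one. When $\Lambda\le2$, Theorem \ref{t13} reduces the claim to the theorem of Fan and Zhao \cite{FZ}. To treat every $\Lambda$, we prove a quantitative form of their bound by averaging the Morse inequalities.

Let $\Sigma$ be non-degenerate and let $\gamma$ be simple. Put $\epsilon_\gamma=(-1)^{\mu(\gamma)-n-1}$. By Theorem \ref{t21}, either all iterates of $\gamma$ are good, or exactly the odd ones are. Put $\nu_\gamma=1$ in the first case and $\nu_\gamma=2$ in the second.

\begin{pro}\label{p41}
Suppose that $\Sigma$ is non-degenerate and has finitely many simple closed characteristics, all of positive mean index. Then, with sums over the simple closed characteristics,
\[
n\le\sum_\gamma\epsilon_\gamma(2-\nu_\gamma)+\sum_{\epsilon_\gamma=-1}\frac{2}{\nu_\gamma\hm(\gamma)}.
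\]
\end{pro}

\begin{proof}
For $J\in\Z$, let $S(J)$ be the sum of $\epsilon_\gamma$ over all good $\gamma^m$ with $\mu(\gamma^m)\le J$. This is a finite sum, and it is empty for $J\ll0$. Write $X_+=\max\{X,0\}$. The Morse inequalities for the complex of Theorem \ref{t22} state that
\begin{equation}\label{e41}
S(J)\le\tfrac12(J-n)_+,\qquad S(J+1)\ge\tfrac12(J-n+2)_+\qquad\text{for }J\equiv n\bmod 2.
\end{equation}
By Theorem \ref{t21}, $S(J)/J$ converges to $\sum\epsilon_\gamma/(\nu_\gamma\hm(\gamma))$. So \eqref{e41} gives Viterbo's resonance identity \cite{V}
\begin{equation}\label{e42}
\sum_\gamma\frac{\epsilon_\gamma}{\nu_\gamma\hm(\gamma)}=\frac12.
\end{equation}

Let $L\ge n$ with $L\equiv n\bmod2$. Add the first inequality of \eqref{e41} over all $J\le L$ with $J\equiv n\bmod 2$. A good $\gamma^m$ is counted $\frac12(L+e_\gamma-\mu(\gamma^m))_+$ times, where $e_\gamma=1$ if $\epsilon_\gamma=1$ and $e_\gamma=2$ if $\epsilon_\gamma=-1$. Hence
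\begin{equation}\label{e43}
\sum_\gamma\epsilon_\gamma\sum_{\gamma^m\text{ good}}\big(L+e_\gamma-\mu(\gamma^m)\big)_+\le\frac{(L-n)(L-n+2)}4.
\end{equation}

By Theorem \ref{t21}, $\mu(\gamma^m)-m\hm(\gamma)=\sum_j(1-2\{m\theta_j\})$, where braces denote the fractional part. This sequence is bounded. By equidistribution, its mean is zero both over all $m$ and over odd $m$. Thus replacing $\mu(\gamma^m)$ by $m\hm(\gamma)$ changes the inner sum in \eqref{e43} by $o(L)$. For $a>0$, as $X\to\infty$,
\[
\sum_{m\ge1}(X-ma)_+=\frac{X^2}{2a}-\frac X2+O(1),\qquad\sum_{m\ge1\text{ odd}}(X-ma)_+=\frac{X^2}{4a}+O(1).
\]
The inner sum in \eqref{e43} is therefore
\[
\frac{L^2}{2\nu_\gamma\hm(\gamma)}+L\bigg(\frac{e_\gamma}{\nu_\gamma\hm(\gamma)}-\frac{2-\nu_\gamma}2\bigg)+o(L).
\]
By \eqref{e42}, the terms in $L^2$ on the two sides of \eqref{e43} agree. Comparing the terms in $L$ and using \eqref{e42} again, we obtain
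\[
\frac12-\sum_{\epsilon_\gamma=-1}\frac1{\nu_\gamma\hm(\gamma)}-\frac12\sum_\gamma\epsilon_\gamma(2-\nu_\gamma)\le\frac{1-n}2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t11}]
We may assume that the number $k$ of simple closed characteristics is finite. By Theorem \ref{t13}, each of them satisfies $\hm(\gamma)\ge2A(\gamma)/c\ge2/\Lambda$. So Proposition \ref{p41} applies. The total contribution of $\gamma$ to its right-hand side is
\begin{enumerate}
\item $2-\nu_\gamma\le1$, if $\epsilon_\gamma=1$;
\item $2/\hm(\gamma)-1\le\Lambda-1$, if $\epsilon_\gamma=-1$ and $\nu_\gamma=1$;
\item $1/\hm(\gamma)\le\Lambda/2$, if $\epsilon_\gamma=-1$ and $\nu_\gamma=2$.
\end{enumerate}
Since $\Lambda/2$ is the average of $1$ and $\Lambda-1$, we get $n\le k\max\{1,\Lambda-1\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c12}]
Since $h_\Sigma\le\sqrt2\,h_K$, we have $c(\Sigma)\le2c(K)$. The condition on the tangent hyperplanes says that $h_K(\nabla H(z))\le\langle\nabla H(z),z\rangle=2$ for $z\in\Sigma$. A closed characteristic $\gamma$ satisfies $-i\dot\gamma=\nabla H(\gamma)$ and $a(\gamma)=A(\gamma)$. Taking $v=\gamma$ in \eqref{e11} gives $c(K)\le(2A(\gamma))^2/(4A(\gamma))=A(\gamma)$. Hence $\Lambda\le2$.
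\end{proof}

\section{Preliminaries for the small mean index case}

Let $p$ be an odd prime and $N=pk$, and let $G=\Z_p\subset\Z_N$ be generated by the shift by $k$. In this section, all coefficients are in $\F_p$. Write $P_s$ for the $G$-pair $(V_N,U^N_s)$. We identify $V_N$ with $(V_k)^p$ by cutting $w$ into $p$ consecutive blocks. The fixed set of $G$ is the diagonal $V_k$, on which $F^N_s=pF^k_{s/p}$. Thus the fixed pair of $P_s$ is $(V_k,U^k_{s/p})$.

\begin{Definition}\label{d51}
A class in $H_G^*(P_s)$ is \textbf{essential} if its restriction to $H^*_G(V_k,U^k_{s/p})$ is non-zero. We denote by $\delta(s)$ the least $d$ such that there is an essential class of degree $d+nN$, with $\delta(s)=\infty$ if there is none.
\end{Definition}

We first bound $\delta$ from above. The construction plays the role of Seidel's equivariant pair-of-pants product \cite{Se, SZ}.

\begin{lem}\label{l52}
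Let $t\le k\varepsilon$ be regular. If $E^d(t;\F_p)\ne0$, then $\delta(pt)\le p(d+n)-n$.
\end{lem}

\begin{proof}
Take $\alpha\ne0$ in $H^{d+nk}(V_k,U^k_t)$, and put $Z=\{F^k_t\ge0\}$. Let $L\subset V_N$ be the subspace given by
\[
y_1=y_{k+1}=\dots=y_{(p-1)k+1}.
\]
It is $G$-invariant, contains the diagonal, and has codimension $n(p-1)$. The formula for $F^N_{pt}(w)$ differs from the sum of the values of $F^k_t$ on the $p$ blocks of $w$ in only one respect: the last summand of each block uses the first $y$-variable of the next block in place of its own. So the two functions agree on $L$. In particular, $Z^p\cap L$ is disjoint from $U^N_{pt}$.

Restrict the class $\alpha^{[p]}$ of Theorem \ref{t24} to $(L,L\setminus Z^p)$, and take the cross product with the Thom class of the representation $L^\perp$. The result lies in $H_G^*(V_N,V_N\setminus(Z^p\cap L))$, and so it restricts to a class $\beta\in H^*_G(P_{pt})$. The degree of $\beta$ is
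\[
p(d+nk)+n(p-1)=nN+p(d+n)-n.
\]
On the diagonal, $\beta$ is the product of the restriction of $\alpha^{[p]}$ and the Euler class of $L^\perp$. The first factor is non-zero by Theorem \ref{t24}. The second is a non-zero multiple of a power of $u$, because $L^\perp$ has no non-zero fixed vector. Multiplication by $u$ is injective on $H^*(V_k,U^k_t)\otimes H^*(BG)$, so $\beta$ is essential.
\end{proof}

The next lemma shows how $\delta$ changes with $s$. The larger group $\Z_{p^2}$ is used to make the degree fall by two in a single step, which is what gives the sharp constant.

\begin{lem}\label{l53}
Suppose that $p$ divides $k$, and let $\Gamma\subset\Z_N$ be the subgroup of order $p^2$. Let $s<s'\le N\varepsilon$ be regular. Assume that
\begin{enumerate}
\item every number in $[s/p,s'/p]$ is regular;
\item $\Gamma$ acts trivially on $H^*(P_s)$ and $H^*(P_{s'})$;
\item the restriction $H^*(P_{s'})\to H^*(P_s)$ is zero.
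\end{enumerate}
If $\delta(s')$ is finite, then $\delta(s)\le\delta(s')-2$. Moreover, $E^d(s';\F_p)\ne0$ for $d=\delta(s')$ or for $d=\delta(s')-1$.
\end{lem}

\begin{proof}
Let $G\subset\Gamma$ act on $S^1$ by rotations, and let $P$ be $P_s$ or $P_{s'}$. We have the Gysin sequence
\begin{equation}\label{e51}
H_G^{j-2}(P)\xrightarrow{\ u\ }H^j_G(P)\longrightarrow H^j(P\times_GS^1).
\end{equation}
The pairs $P\times_GS^1$ and $P\times_\Gamma S^1$ fiber over the circles $S^1/G$ and $S^1/\Gamma$ with fiber $P$. Let $\theta_G$ and $\theta_\Gamma$ be the generators of the first cohomology of these circles. By (2) and the Wang sequence, every class of $H^*(P)$ extends to $P\times_\Gamma S^1$, and the classes which vanish on the fiber are the multiples of $\theta_\Gamma$. The covering $\pi:P\times_GS^1\to P\times_\Gamma S^1$ is the identity on the fiber, and $\pi^*\theta_\Gamma=p\,\theta_G=0$.

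Extend a basis of $H^*(P_{s'})$ to classes $\omega_1,\omega_2,\dots$ on $P_{s'}\times_\Gamma S^1$. By the Leray--Hirsch theorem, the classes $\pi^*\omega_l$ and $\theta_G\,\pi^*\omega_l$ form a basis of $H^*(P_{s'}\times_GS^1)$. By (3), the restriction of $\omega_l$ to $P_s\times_\Gamma S^1$ vanishes on the fiber. It is thus a multiple of $\theta_\Gamma$, and $\pi^*$ sends it to zero. Hence
\[
H^*(P_{s'}\times_GS^1)\to H^*(P_s\times_GS^1)
\]
is zero. By \eqref{e51}, the restriction to $P_s$ of any class in $H^*_G(P_{s'})$ is divisible by $u$.

Let $\beta\in H_G^*(P_{s'})$ be an essential class of the least degree, and write its restriction to $P_s$ as $u\beta'$. By (1) and Lemma \ref{l31}, the inclusion of the two fixed pairs is an isomorphism on cohomology. So $u\beta'$ is essential, and then so is $\beta'$. This gives $\delta(s)\le\delta(s')-2$.

By minimality, $\beta$ itself is not divisible by $u$. So its image in $H^*(P_{s'}\times_GS^1)$ is non-zero by \eqref{e51}. The basis above now shows that $H^*(P_{s'})$ is non-zero in the degree of $\beta$ or in the degree one less.
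\end{proof}

\section{The small mean index case}

In this section we complete the proof of Theorem \ref{t13}. A closed characteristic of small mean index gives a cohomology class whose degree is small compared to its action, and any such class forces linear growth.

\begin{pro}\label{p61}
Let $\gamma$ be a non-degenerate simple closed characteristic with $\hm(\gamma)<2A(\gamma)/c$. Then there are a regular number $t$ and an integer $d$ such that $E^d(t;\Q)\ne0$ and $d+n<2t/c$.
\end{pro}

\begin{proof}
If $m$ is a large prime, no eigenvalue of the linearized return map of $\gamma$ is an $m$-th root of unity, so $\gamma^m$ is non-degenerate. By part 2 of Lemma \ref{l34}, $E^d(t;\Q)\neq0$ for some regular $t>mA(\gamma)-1$ and some $d\le m\hm(\gamma)+n+1$. The required inequality holds once $m$ is large enough.
\end{proof}

\begin{pro}\label{p62}
Suppose that $E^d(t;\Q)\ne0$ for a regular number $t$ and an integer $d$ with $d+n<2t/c$. Then $\liminf_{T\to\infty}\cN(T)/T>0$.
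\end{pro}

\begin{proof}
Choose $b>t$ such that every number in $[t,b]$ is regular. Choose $r>0$, $c'$, and $c''$ with
\[
d+n<rt,\qquad c<c'<c''<2/r.
\]
Let $p$ be an odd prime which is so large that
\begin{equation}\label{e61}
p(d+n)+3n+1<rpt
\end{equation}
and $p(b-t)>3c''$. The regular numbers are dense, so we can find regular numbers $s_0>s_1>\dots>s_q$ in $[pt,pb]$ with
\[
c'\le s_j-s_{j+1}\le c'',\qquad q\ge\frac{p(b-t)}{c''}-2.
\]

\emph{Step 1: the choice of $N$.} Let $D$ be the largest of the total dimensions of the spaces $E^*(s_j;\F_p)$. By Lemma \ref{l33}, it does not depend on $N$. Take $k=p^e$ and $N=p^{e+1}$, with $e\ge1$ so large that $p^{e-1}\ge D$ and $N\ge\max\{2M,2pb/\varepsilon\}$. Here $M$ is given by Lemma \ref{l35}. Let $g$ be the automorphism of $H^*(P_{s_j};\F_p)$ induced by the shift by one. Since $(g-1)^N=g^N-1=0$, the map $g-1$ is nilpotent, and so $(g-1)^D=0$. Therefore
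\[
g^{p^{e-1}}-1=(g-1)^{p^{e-1}}=0.
\]
This says that the subgroup of $\Z_N$ of order $p^2$ acts trivially on $H^*(P_{s_j};\F_p)$. Together with Lemma \ref{l35}, it shows that each pair $s_{j+1}<s_j$ satisfies the three hypotheses of Lemma \ref{l53}.

\emph{Step 2: a sequence of closed characteristics.} Put $\delta_j=\delta(s_j)$. By Lemma \ref{l31} and Lemma \ref{l33}, $E^d(s_0/p;\F_p)\ne0$. Hence Lemma \ref{l52} and Lemma \ref{l53} give
\begin{equation}\label{e62}
\delta_0\le p(d+n),\qquad\delta_{j+1}\le\delta_j-2\quad\text{for }0\le j<q.
\end{equation}
Let $0\le j<q$. By Lemma \ref{l53}, $H^*(P_{s_j};\F_p)$ is non-zero in the degree $\delta_j+nN$ or in the degree $\delta_j-1+nN$. Its restriction to $P_{s_{j+1}}$ is zero. By part 1 of Lemma \ref{l34}, there is a closed characteristic $\gamma_j$ with
\begin{equation}\label{e63}
s_{j+1}<A(\gamma_j)<s_j,\qquad|\hm(\gamma_j)-\delta_j|\le3n+1.
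\end{equation}
By \eqref{e61}, \eqref{e62}, and \eqref{e63}, we have $\hm(\gamma_j)<rpt\le rA(\gamma_j)$.

\emph{Step 3: counting the simple ones.} Suppose that $\gamma_j$ and $\gamma_l$, with $j<l$, are iterates of one simple closed characteristic. Then they have the same ratio $\hm/A$, and this ratio is less than $r$. Since $0<A(\gamma_j)-A(\gamma_l)\le c''(l-j+1)$, it follows from \eqref{e62} and \eqref{e63} that
\[
2(l-j)-6n-2\le\hm(\gamma_j)-\hm(\gamma_l)\le rc''(l-j+1).
\]
As $rc''<2$, we get
\[
l-j\le C_1:=\frac{6n+4}{2-rc''}.
\]
So at most $C_1+1$ of $\gamma_0,\dots,\gamma_{q-1}$ are iterates of the same simple closed characteristic. Hence
\[
\cN(pb)\ge\frac1{C_1+1}\bigg(\frac{p(b-t)}{c''}-2\bigg).
\]
The constants $t$, $b$, $c''$, and $C_1$ do not depend on $p$. For every large $T$, there is a prime $p$ with $T/2\le pb\le T$ by Bertrand's postulate, and the claim follows.
\end{proof}

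\begin{rem}\label{r63}
Consider the ellipsoid $\sum_j\pi|z_j|^2/a_j=1$, where $1=a_1<a_2<\dots<a_n$ are linearly independent over $\Q$. It is non-degenerate and has exactly $n$ simple closed characteristics. Its capacity is $c=1$, and every closed characteristic satisfies
\[
\frac{\hm(\gamma)}{A(\gamma)}=2+\sum_{j=2}^n\frac2{a_j}.
\]
This is arbitrarily close to $2$ when $a_2$ is large. So the constant in Theorem \ref{t13} cannot be increased.
\end{rem}

\end{document}
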